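\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\bf C}}
\newcommand{\OO}{{\cal O}}
\begin{document}
\begin{center}
{\Large \bf Characterization of Hermitian symmetric spaces of rank 2}

\medskip
{\Large \bf and their linear sections by the secant defect}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

A {\bf manifold} $X \subset \PP V$ will mean a smooth, irreducible, non-degenerate complex projective variety, different from $\PP V$. Let $n=\dim X$ and let $SX$ be the secant variety. The {\bf secant defect} of $X$ is $\delta = 2n+1-\dim SX$. Zak [Z] proved

\medskip
{\bf Theorem A (Zak)} {\it If $SX \neq \PP V$, then $\dim \PP V \geq \frac32 n+2$. Equality holds exactly for the Veronese surface, $\PP_2\times\PP_2$, the Grassmannian $Gr(2,6)$ and the Cayley plane ${\bf OP}_2$.}

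\medskip
Griffiths and Harris [GH] proposed to study such varieties through their fundamental forms. Landsberg [L1, L2] and Hwang--Yamaguchi [HY] showed that most Hermitian symmetric spaces are determined by these forms. In their theorems the forms are prescribed. To classify secant defective manifolds one has to derive the form from the defect, and the known classifications do this when $\delta$ is comparable with $n$.

Following [R1], we call $X$ {\bf LQEL} if two general points lie on a quadric of dimension $\delta$ contained in $X$. We call it {\bf QEL} if moreover this quadric is the whole entry locus, that is, the locus cut on $X$ by the secant lines through a general point of $SX$. Write ${\bf S}_{10}\subset\PP_{15}$ for the spinor tenfold.

\medskip
{\bf Theorem B (Russo [R1])} {\it An LQEL manifold with $\delta>n/2$ is a hyperquadric, $\PP_1\times\PP_2$, $Gr(2,5)$, ${\bf S}_{10}$, or a hyperplane section of one of the last two.}

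\medskip
Russo also treated $\delta=n/2$, and Fu [Fu] proved that $\delta\leq (n+8)/3$ for LQEL manifolds other than hyperquadrics. Ionescu and Russo conjectured that a QEL manifold whose Picard group is generated by $\OO(1)$ comes from a rational homogeneous space by linear sections and isomorphic projections ([IR1]; see [IR4] for the LQEL version).

Our main result is a classification in which no relation between $\delta$ and $n$ is assumed. Recall that $X$ has {\bf property $N_2$} if it is projectively normal, its ideal is generated by quadrics, and the relations among these quadrics are generated by linear ones. Linear sections are understood to be transversal, and codimension $0$ is allowed.

\medskip
{\bf Theorem 1} {\it Let $X$ be a manifold with property $N_2$ and $\delta\geq3$. Then $X$ is a linear section of an irreducible compact Hermitian symmetric space of rank 2 in its minimal embedding. More precisely, $X$ is one of the following.
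\begin{itemize}
\item A hyperquadric.
\item A linear section of codimension $\leq1$ of $Gr(2,m)$, $m\geq5$.
\item A linear section of codimension $\leq3$ of ${\bf S}_{10}$.
\item A linear section of codimension $\leq5$ of ${\bf OP}_2$.
\end{itemize}}

Conversely, the manifolds in this list of dimension $\geq 3$ are well known to have property $N_2$ and $\delta\geq3$. Linear syzygies cannot be dropped, as intersections of two quadrics show. For $\delta=1$ and $\delta=2$, the Veronese and Segre varieties give further examples.

\medskip
{\bf Corollary} {\it A manifold with property $N_2$ whose dimension exceeds its codimension is a linear section of a hyperquadric, $\PP_1\times\PP_k$, $Gr(2,5)$, $Gr(2,6)$, ${\bf S}_{10}$ or ${\bf OP}_2$.}

\medskip
For comparison, [IR3] and [W] classify the manifolds of codimension $c$ cut out by quadrics in the range $n\geq 2c-1$. Our second theorem needs no hypothesis on the equations.

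\medskip
{\bf Theorem 2} {\it (1) A QEL manifold with $SX=\PP V$ and $\delta\geq3$ is a hyperquadric or a linear section of $Gr(2,5)$ or ${\bf S}_{10}$.

(2) An LQEL manifold with $SX\neq\PP V$ and $\delta\geq5$ is an isomorphic projection of a linear section of ${\bf OP}_2$.}

\medskip
So the conjecture of Ionescu and Russo holds for QEL manifolds with $\delta\geq5$. It holds for $\delta\geq3$ if $SX=\PP V$ or if $X$ has property $N_2$. We do not settle its other cases, nor the question from [LV] whether $\delta$ is bounded for arbitrary manifolds with $SX\neq\PP V$.

The proofs follow Russo's method of passing repeatedly to the variety of lines through a general point. In Section 2 we show that the second fundamental form inherits linear syzygies; the analogue for quadratic equations is used in [IR3]. Two such steps lead to a quadratic Cremona transformation with linear syzygies. In Section 3 we prove that the transformations which arise exist only in $\PP_2$ and $\PP_4$, and we determine the second fundamental form of $X$. The canonical class computations there are in the tradition of [E] and [ES]. In Section 4 we reconstruct $X$ from its second fundamental form. For the homogeneous members of the list this step is known ([L2], [HY], [Mk]). Our argument covers their linear sections as well, and its only cohomological input is the Borel--Weil theorem.

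\section{Second fundamental forms and linear syzygies}

We write $\PP T$ for the space of lines in $T$, and $\hat X$, $\hat T_x$ for the affine cone and the affine tangent space. A manifold is {\bf prime} if its Picard group is generated by $\OO(1)$. It is {\bf filling} if $SX=\PP V$. We put
$$e(X)=n-\delta .$$
A filling manifold has codimension $e(X)+1$. An LQEL manifold with $e(X)=0$ is a hyperquadric.

Let $q:T\to N$ be a quadratic map, with polarization $q(u,v)$ and base scheme $Y\subset\PP T$. A {\bf linear syzygy} of $q$ is a bilinear map $\rho:T\times N\to C$ such that $\rho(t,q(t))=0$ for all $t$. We say that $q$ is {\bf linearly presented} if, for some $\rho$, the sequence of sheaves
\begin{equation}\label{pres}
C^*\otimes\OO(-1)\stackrel{\rho}{\longrightarrow}N^*\otimes\OO\stackrel{q}{\longrightarrow}{\cal I}_Y(2)\longrightarrow0
\end{equation}
is exact. The quadrics through a manifold with property $N_2$ give such a map.

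Suppose that $q$ is linearly presented and $Y$ is smooth. The restriction of $q$ to a general linear subspace is then linearly presented. Moreover, the Rees algebra of ${\cal I}_Y$ is its symmetric algebra, so that, as schemes,
\begin{equation}\label{blow}
{\rm Bl}_Y\PP T=\{\rho=0\}\subset\PP T\times\PP N .
\end{equation}
In particular, all fibers of ${\rm Bl}_Y\PP T\to\PP N$ are linear spaces.

For a manifold $Y\subset\PP T$ and $y\in Y$, choose a splitting $\hat T_y=\CC y\oplus A$. The second fundamental form $II_y:A\to T/\hat T_y$ sends $u$ to the class of $v$, where $y+su+s^2v+\cdots$ is an arc in $\hat Y$. For general $y$, all lines on $Y$ through $y$ are free. Hence they form a smooth scheme $Y_y\subset\PP A$, whose dimension at a line $\ell$ is $-K_Y\cdot\ell-2$.

\medskip
{\bf Lemma 1} {\it Let $q:T\to N$ vanish on a manifold $Y$. For $y\in Y$, put $B=q(y,T)$.

(1) If $u\in A$ and $v$ represents $II_y(u)$, then $q(u)=-2q(y,v)$ and $q(u,v)\in B$. In particular, $q(\hat T_y,\hat T_y)\subset B$.

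(2) Suppose that $y$ is general and that $Y$ coincides with the base scheme of $q$ near $y$. Then $II_y$ is isomorphic to $q|_A:A\to B$, and its base scheme is $Y_y$.}

\medskip
{\it Proof}. For (1), take the coefficients of $s^2$ and $s^3$ in the equation $q(y+su+s^2v+\cdots)=0$.

In (2), the map $q(y,\cdot)$ identifies $T/\hat T_y$ with $B$, which gives the first assertion. The equations $q(y,u)=q(u)=0$ define the scheme of lines through $y$ in the base scheme of $q$. A flat family of such lines over an Artin ring lies in $Y$ near $y$, and hence everywhere. $\Box$

\medskip
We will use the following results of [R1, Propositions 1.3 and 1.4, Theorems 2.1 and 2.3]. The first assertion goes back to Vermeire [V].

\medskip
{\bf Theorem 3 (Russo)} {\it (1) A manifold with property $N_2$ is QEL. A filling QEL manifold is linearly normal. The LQEL property is preserved under isomorphic projection, in both directions.

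(2) Let $X$ be LQEL with $\delta\geq1$. The quadric through two general points is smooth, and its conics have anticanonical degree $n+\delta$. For general $x$, the rational map defined by $II_x$ has the same image as the projection of $X$ from its tangent space at $x$. This image has dimension $e(X)$.

(3) If moreover $\delta\geq3$, then $X$ is prime, of index $(n+\delta)/2$. The variety of lines $X_x$ is a filling QEL manifold with secant defect $\delta-2$, and $e(X_x)=e(X)/2$.}

\medskip
{\bf Lemma 2} {\it In Theorem 3 (3), the manifold $Y=X_x$ coincides with the base scheme of $q=II_x:T\to N$ near a general point of $Y$.}

\medskip
{\it Proof}. For general $y,y'\in\hat Y$, the vector $t=y+y'$ is general in $T$. So $q(t,T)$ has dimension $e(X)+1=2e(Y)+1$. It lies in $q(y,T)+q(y',T)$, and both summands contain $q(y,y')\neq0$. Hence $\dim q(y,T)\geq e(Y)+1={\rm codim}\,Y$. $\Box$

\medskip
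{\bf Proposition 1} {\it Let a manifold $Y$ be the base scheme of a linearly presented quadratic map $q$. Then the second fundamental form of $Y$ at a general point $y$ is linearly presented.}

\medskip
{\it Proof}. We use Lemma 1. Put $Y'=Y_y=Y\cap\PP A$. Let $\Xi=B^\perp\subset N^*$ be the space of quadrics in the system that are singular at $y$. They vanish on $A$. Restrict (\ref{pres}) to $\PP A$ and divide by $\Xi$. This gives an exact sequence
$$C^*\otimes\OO(-1)\longrightarrow B^*\otimes\OO\longrightarrow{\cal J}\longrightarrow0,$$
where ${\cal J}$ is the quotient of ${\cal I}_Y(2)\otimes\OO_{\PP A}$ by the subsheaf generated by $\Xi$. It suffices to show that the natural surjection ${\cal J}\to{\cal I}_{Y'}(2)$ is an isomorphism. This is clear outside $Y'$.

Let $u\in Y'$ and let $\ell\subset Y$ be the line joining $y$ to $u$. Let $c$ be the codimension of $Y$. The codimension of $Y'$ in $\PP A$ at $u$ is $p=\dim Y+1+K_Y\cdot\ell$. The twisted conormal bundle ${\cal E}=N_Y^*(2)|_\ell$ has degree $c-p$. It is globally generated, and ${\cal E}(-1)$ is a sub-bundle of a trivial bundle. Therefore
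$${\cal E}\cong\OO(1)^{c-p}\oplus\OO^{p}.$$
By (\ref{pres}), the kernel of $N^*\otimes\OO_\ell\to{\cal E}$ is a quotient of $C^*\otimes\OO_\ell(-1)$. So its $H^1$ vanishes and $N^*\to H^0({\cal E})$ is surjective. The space $\Xi$ maps onto the sections vanishing at $y$, and their values at $u$ span a space of dimension $c-p$.

We can thus choose $g_1,\ldots,g_{c-p}\in\Xi$ and $f_1,\ldots,f_p\in N^*$ which form a regular sequence generating ${\cal I}_Y$ at $u$. Their relations are generated by the Koszul relations. On $\PP A$ the $g_i$ vanish, so the $f_j$ generate ${\cal I}_{Y'}$. As $p$ is the codimension, the $f_j$ remain a regular sequence there. Hence the quotient of ${\cal I}_Y\otimes\OO_{\PP A}$ by the $g_i$ is already ${\cal I}_{Y'}$ at $u$. $\Box$

\section{Filling manifolds}

The following is the main step in the proof of Theorem 1. The two values of $e$ are realized by the quadrics through three points in $\PP_2$ and through an elliptic quintic in $\PP_4$.

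\medskip
{\bf Proposition 2} {\it Let $e\geq2$ be even and $\dim A=\dim B=e+1$. Let $\varphi:A\to B$ be a dominant, linearly presented quadratic map whose base scheme is smooth of pure codimension $e/2+1$. Then $e=2$ or $e=4$.}

\medskip
{\it Proof}. Let $P\subset\PP A\times\PP B$ be the blow-up of the base scheme. By (\ref{blow}), it is cut out by a linear syzygy $\rho:A\times B\to C$. The projection to $\PP B$ is surjective with linear fibers, so both projections are birational. Let $\eta$ and $\sigma$ be the hyperplane classes of $\PP A$ and $\PP B$. The exceptional divisor is $E=2\eta-\sigma$, and
$$K_P=-(e+1)\eta+\tfrac e2E=-\eta-\tfrac e2\sigma .$$

The differential of $\rho$ embeds the normal bundle of $P$, twisted by $-\eta-\sigma$, as a sub-bundle ${\cal S}\subset C\otimes\OO_P$ of rank $e$. Its fibers are
$${\cal S}_{(u,a)}=\rho(A,a)+\rho(u,B).$$
The quotient ${\cal Q}$ has rank $r=\dim C-e$, and adjunction gives
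$$c_1({\cal Q})=e(\eta+\sigma)-K_P-(e+1)(\eta+\sigma)=(\tfrac e2-1)\sigma .$$
If $r=0$, then $e=2$. Assume $r\geq1$. The Pl\"ucker coordinates of ${\cal Q}$ are sections of $(\frac e2-1)\sigma$ without common zero, so they come from $\PP B$. Hence ${\cal Q}$ is the pull-back of a quotient bundle ${\cal Q}_0$ of $C\otimes\OO_{\PP B}$.

Consider the projective bundles
$$I=\PP{\cal Q}^*\subset P\times\PP C^*,\qquad I_0=\PP{\cal Q}_0^*\subset\PP B\times\PP C^* .$$
They have dimension $e+r-1=\dim\PP C^*$ and the same image in $\PP C^*$. If $\zeta$ is the hyperplane class of $\PP C^*$, then
\begin{equation}\label{can}
K_I=-\eta-\sigma-r\zeta,\qquad K_{I_0}=-(\tfrac e2+2)\sigma-r\zeta .
\end{equation}
Let $\xi$ be a general point of the image, and let $\Phi\subset P$ and $\Phi_0\subset\PP B$ be the fibers over it. They are smooth, of some dimension $f$.

Let $U\subset P$ be a dense open set on which both projections are open embeddings. At $(u,a)\in U$ the tangent space of $P$ surjects onto both factors. Hence ${\cal S}_{(u,a)}=\rho(A,a)=\rho(u,B)$. So $\Phi\cap U$ is defined by linear conditions on $u$, and also by linear conditions on $a$. Since $\xi$ is general, every component of $\Phi$ and of $\Phi_0$ meets $U$ or its image. It follows that $\Phi_0$ is a linear space, and that $\Phi$ maps birationally onto a linear subspace $\PP_f\subset\PP A$.

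Suppose $f=0$. Then $I_0\to\PP C^*$ is birational, so it pushes $K_{I_0}$ forward to $-(e+r)\zeta$. It pushes $\sigma$ forward to $s\zeta$ for an integer $s$. By (\ref{can}),
$$s\,(e/2+2)=e .$$
Thus $0<s<2$. So $s=1$ and $e=4$.

Suppose $f\geq1$. The canonical class of a general fiber is the restriction of (\ref{can}). On $\Phi_0\cong\PP_f$ this gives $f=e/2+1$. On $\Phi$ it gives $K_\Phi=-3\eta+E|_\Phi$, where $E|_\Phi$ is effective. Pushing forward to $\PP_f\subset \PP A$ yields $f+1\leq3$. So $e=2$. $\Box$

\medskip
Next we collect what is needed from known classifications.

\medskip
{\bf Lemma 3} {\it Let $Y\subset\PP T$ be a filling QEL manifold with secant defect $\delta\geq1$ and $e=e(Y)\geq1$. Then one of the following holds.

(a) $Y$ is $\PP_1\times\PP_{e+1}$ or a hyperplane section of it.

(b) $Y$ is prime of index $e/2+\delta$. In particular $e$ is even.

In case (b), $Y$ is a linear section of $Gr(2,5)$ if $e=2$, and of ${\bf S}_{10}$ if $e=4$.}

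\medskip
{\it Proof}. The manifold $Y$ is linearly normal, and two general points lie on a smooth conic. By [IR2, Theorem 2.2], such a manifold of dimension $d$ is prime or one of the following:
\begin{itemize}
\item $v_2(\PP_d)$, or its projection from the span of some $v_2(\PP_s)$ with $s\leq d-2$;
\item a Segre variety $\PP_a\times\PP_b$;
\item a hyperplane section of $\PP_a\times\PP_b$ with $a,b\geq2$.
\end{itemize}
Comparing dimensions, the filling ones with $e\geq1$ are $\PP_1\times\PP_b$ and the projection with $s=d-2$. The latter is a hyperplane section of $\PP_1\times\PP_d$. This is (a).

If $Y$ is prime, its index is $(d+\delta)/2=e/2+\delta$ by Theorem 3 (2). Also $h^0(\OO_Y(1))=d+e+2$. For $e=2$, this makes $Y$ a del Pezzo manifold of degree 5, hence a linear section of $Gr(2,5)$ by [Fj]. For $e=4$, it makes $Y$ a prime Fano manifold of index $d-2$ and genus 7, hence a linear section of ${\bf S}_{10}$ by [Mu]. $\Box$

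\medskip
{\bf Proposition 3} {\it Let $Y$ be as in Lemma 3. If $Y$ is the base scheme of a linearly presented quadratic map, then $Y$ is a linear section of $\PP_1\times\PP_{e+1}$, $Gr(2,5)$ or ${\bf S}_{10}$.}

\medskip
{\it Proof}. We may assume that $Y$ is prime. At a general point, $II_y:A\to B$ is linearly presented by Proposition 1. It is dominant by Theorem 3 (2), since $\dim B=e+1$. Its base scheme $Y_y$ is smooth of pure dimension $e/2+\delta-2$ in $\PP A=\PP_{e+\delta-1}$. The restriction of $II_y$ to a general subspace of $A$ of dimension $e+1$ therefore satisfies the hypotheses of Proposition 2. So $e=2$ or $4$, and Lemma 3 applies. $\Box$

\medskip
For Theorem 2 we use ramification in place of syzygies. The {\bf critical set} of a quadratic map $q:T\to N$ is $\{t\in T\;|\;q(t,T)\neq N\}$. For a manifold $X\subset\PP V$, let ${\cal T}_X=\{(x,[t])\;|\;t\in\hat T_x\}$ be the bundle of projective tangent spaces. Let $\tau:{\cal T}_X\to\PP V$ be the second projection, and let $H=\tau^*\OO(1)$. If $X$ is filling and $\delta\geq1$, then $\tau$ is surjective ([Z, I.1.4]).

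\medskip
{\bf Proposition 4} {\it Let $X$ be a filling QEL manifold with $\delta\geq3$. For general $x$, the critical set of $II_x$ contains no hypersurface.}

\medskip
{\it Proof}. The differential of $\tau$ at $(x,[x+t])$ is surjective exactly when $t$ is not critical for $II_x$. So it suffices to show that $\tau$ is not critical along a prime divisor $D$.

For general $p$, each tangent line through $p$ is a limit of secant lines through $p$. So $\tau^{-1}(p)$ is the section of the entry locus by the polar hyperplane of $p$. This is a smooth quadric of dimension $\delta-1$. In particular, all fibers of $\tau$ are connected.

If $D$ exists, it misses the general fiber. Since ${\cal T}_X$ has Picard number 2, the divisor $D$ is numerically a positive multiple of $H$. Hence it is a union of fibers and its image $D'$ is a hypersurface. Thus $\tau^*D'=\mu D$ for some $\mu\geq1$. Over a general line, $\tau$ has a section by [GHS], so $\mu=1$. But then $\tau$ is a submersion at a general point of $D$, a contradiction. $\Box$

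\medskip
{\bf Proposition 5} {\it Let $Y\subset\PP T$ be as in Lemma 3, and let $q:T\to N$ be a quadratic map with $\dim N=2e+1$ whose base scheme coincides with $Y$ near a general point of $Y$. If $e>2$, then the critical set of $q$ contains a hypersurface.}

\medskip
{\it Proof}. In case (a) of Lemma 3, the quadrics through $Y$ are the $2\times2$ minors of a matrix. They define a map $q_0$ from $T$ to the cone over $W=Gr(2,e+2)$, and $q=\pi\circ q_0$ with $\pi$ linear. The determinant of $\pi$ on the affine tangent bundle of $W$ is a section of $\OO_W(e-1)$. Its pull-back is a form of degree $2e-2$ on $T$, whose zeros are critical for $q$.

In case (b), we work on ${\cal T}_Y$. Let $h$ be the pull-back of the hyperplane class of $Y$. Let ${\cal V}$ be the bundle with fiber $T/\hat T_y$ at $(y,[t])$. It has rank $e+1$ and $c_1({\cal V})=(\frac e2+1)h$. The assignment $t\mapsto II_y(t)$, extended to $\hat T_y$ by setting $II_y(\lambda y+u)=II_y(u)$, is a map
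$$\OO(h-2H)\longrightarrow{\cal V}.$$
Its zero locus has codimension $\geq2$. Indeed, over a general $y$ this locus is the cone over $Y_y$ by Lemma 1, and so has codimension $e/2+1$. Also, $II_y$ cannot vanish identically for all $y$ in a divisor, because the Gauss map of $Y$ is finite ([Z, I.2.8]). Off the zero locus we obtain a line sub-bundle ${\cal L}\subset{\cal V}$.

Locally, choose $v_0,\ldots,v_e\in T$ representing a frame of ${\cal V}$, with $v_0$ spanning ${\cal L}$. Put
$$g=q(y,v_0)\wedge\cdots\wedge q(y,v_e)\wedge q(t,v_1)\wedge\cdots\wedge q(t,v_e)\in\Lambda^{2e+1}N .$$
By Lemma 1 (1), both $q(t,\hat T_y)$ and $q(t,v_0)$ lie in $q(y,T)$. So $g$ defines a global section of the dual of
$$\det({\cal V}(-h))\otimes\det(({\cal V}/{\cal L})(-H)),$$
and $t$ is critical for $q$ wherever $g=0$. The class of this dual is
$$-(e+2)h+(e+1)h+(h-2H)+eH=(e-2)H .$$
The section $g$ extends to ${\cal T}_Y$. Since $e>2$, its zero locus meets the preimage of every line in $\PP T$. So the image of this locus contains a hypersurface. $\Box$

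\section{Reconstruction from the second fundamental form}

Let $Z$ be one of the Hermitian symmetric spaces in the table below. Its minimal embedding is the closure of $\{(1,t,q_0(t))\}$ in $\PP V_0$, where $V_0=\CC\oplus T_0\oplus N_0$ and $q_0:T_0\to N_0$ is the second fundamental form. The components of $q_0$ generate the ideal of the variety of lines $Y_0$. The image of $q_0$ is the cone over a homogeneous space $W$.

\begin{center}
\begin{tabular}{c|c|c|c|c|c}
$Z$&$\delta(Z)$&$T_0$&$N_0$&$Y_0$&$W$\\ \hline
$Gr(2,k+2),\ k\geq3$&4&$\CC^2\otimes\CC^k$&$\Lambda^2\CC^k$&$\PP_1\times\PP_{k-1}$&$Gr(2,k)$\\
${\bf S}_{10}$&6&$\Lambda^2\CC^5$&$\Lambda^4\CC^5$&$Gr(2,5)$&$\PP_4$\\
${\bf OP}_2$&8&$\CC^{16}$&$\CC^{10}$&${\bf S}_{10}$&${\bf Q}_8$
\end{tabular}
\end{center}

In the three cases, the wedge product, the contraction and the Clifford product give a linear syzygy $\rho_0:T_0\times N_0\to C_0$. The kernels ${\cal K}_a$ of $\rho_0(\cdot,a)$, for $[a]\in W$, form a bundle ${\cal K}$ of rank $\delta(Z)$. We have $q_0({\cal K}_a)=\CC a$ and ${\rm Bl}_{Y_0}\PP T_0=\PP{\cal K}$.

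The quotient ${\cal F}=(T_0\otimes\OO_W)/{\cal K}$ is an irreducible homogeneous bundle. So $H^0(W,{\cal F}(1))$ is an irreducible module by the Borel--Weil theorem, and the natural non-zero map
\begin{equation}\label{bw}
{\rm Hom}(N_0,T_0)\longrightarrow H^0(W,{\cal F}(1))
\end{equation}
is surjective.

Now let $X\subset\PP V$ be LQEL with $\delta\geq3$. Write $V=\CC x\oplus T\oplus N$, where $x$ is general and $\hat T_x=\CC x\oplus T$. Suppose that $Y=X_x$ is a linear section $Y_0\cap\PP T$, for an embedding $T\subset T_0$. Put $q=q_0|_T$. Since $Y_0$ is arithmetically Cohen--Macaulay, the components of $q$ span the quadrics through $Y$. So
$$II_x=\pi\circ q$$
for a linear map $\pi:N_0\to N$, which is surjective by Theorem 3 (2). Comparing the codimensions of $Y$ and $Y_0$ gives $e(X)=e(Z)=\dim W$. Hence $j=\dim Z-n$ equals $\delta(Z)-\delta$.

\medskip
{\bf Proposition 6} {\it In this situation, suppose that $X$ is linearly normal and that $\pi$ is injective on $\hat W$. Then $X$ is a linear section of $Z$ of codimension $j$.}

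\medskip
{\it Proof}. By transversality, ${\rm Bl}_Y\PP T$ is the preimage of $\PP T$ in $\PP{\cal K}$. It maps onto $W$ with linear fibers of dimension $\geq2$. Its exceptional divisor is irreducible and meets every fiber. Therefore $q(T)$ contains the general point of every divisor in $\hat W$.

Let $(\lambda,t,z)$ be the coordinates on $V$. On the chart $\lambda=1$, near $x$, the manifold $X$ is a graph $z=II_x(t)+O(t^3)$. By Theorem 3 (2), $z$ maps $\hat X$ dominantly to $\pi(\hat W)$.

{\it Step 1: $\pi$ is an isomorphism.} The map $\hat W\to\pi(\hat W)$ is finite and birational. So $z$ lifts to a rational map $\tilde z$ from $\hat X$ to $\hat W$, homogeneous of degree one. Its components are integral over $\CC[z]$, hence regular on $\hat X\setminus0$. By linear normality they are linear forms. As $\|\tilde z\|\leq{\rm const}\cdot\|z\|$ on $\hat X$, they vanish on $\hat T_x$. Thus $\tilde z$ is induced by a linear map $N\to N_0$. This map is onto because $\hat W$ spans $N_0$. From now on we identify $N=N_0$ and $II_x=q$.

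{\it Step 2: $\CC(W)$ is algebraically closed in $\CC(X)$.} If a form $g$ of degree $m$ is non-zero on $\hat W$, then $g(z)$ has order $2m$ at $x$, with initial form $g(q(t))$. So the valuation ${\rm ord}_x$ is trivial on $\CC(W)$. It is then trivial on the algebraic closure $K$ of $\CC(W)$ in $\CC(X)$. Passing to the residue field embeds $K$ in $\CC(\PP T)$ over $\CC(W)$. The general fiber of $q:\PP T\dashrightarrow W$ is irreducible, so $K=\CC(W)$.

{\it Step 3: there is a linear map $f:N_0\to T_0$ with $\rho_0(t+f(z),z)=0$ on $\hat X$.} Let $Q\subset X$ be the quadric of dimension $\delta$ through $x$ and a general point $p$. It is a component of a general fiber of $[z]:X\dashrightarrow W$. Its linear span is $\CC x\oplus\Pi\oplus\CC p$, where $\Pi\subset T$ is its tangent space at $x$. We have $q(\Pi)=\CC z(p)$, so $\rho_0(\Pi,z(p))=0$. At a point $\alpha x+u+\beta p$ of the span, with $u\in\Pi$, it follows that
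$$z=\beta z(p),\qquad\rho_0(t,z)=\beta^2\rho_0(t(p),z(p)).$$
By Step 2, we can write $\rho_0(t,z)=\gamma(z)$ on $\hat X$, where $\gamma$ is a rational map on $\hat W$, homogeneous of degree two.

We claim that $\gamma$ is regular. The coordinate ring of $\hat W$ is factorial. Write a component of $\gamma$ as $g_1/g_2$ with coprime forms. Then $g_2(z)$ divides $g_1(z)$ in the local ring of $X$ at $x$. Taking initial forms, $g_2(q(t))$ divides $g_1(q(t))$. Since $q(T)$ contains the general point of each component of $\{g_2=0\}$, the form $g_1$ vanishes on $\{g_2=0\}$. So $g_2$ is constant.

The map $\rho_0$ embeds ${\cal F}(1)$ as a sub-bundle of $C_0\otimes\OO_W(2)$. The section $\gamma$ lies in this sub-bundle generically, hence everywhere. By (\ref{bw}), $\gamma(z)=-\rho_0(f(z),z)$ for some linear $f$.

{\it Step 4: conclusion.} Put $\tilde t=t+f(z)$. Where $z\neq0$ we have $\tilde t\in{\cal K}_z$, and so
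$$q_0(\tilde t)=\mu z$$
for a regular function $\mu$, homogeneous of degree one. Since $X$ is prime and $\dim N\geq2$, the locus $z=0$ has codimension $\geq2$ in $X$. So $\mu$ is a linear form on $V$. Comparing initial forms gives $\mu(x)=1$. The linear map
$$V\longrightarrow V_0,\qquad(\lambda,t,z)\longmapsto(\mu,\tilde t,z)$$
is therefore injective, and it sends $X$ into $Z$.

The image of $V$ has codimension $j$, and $\PP V$ is transversal to $Z$ at $x$. Hence the natural map $N_{X/Z}\to\OO_X(1)^j$ is generically an isomorphism. The indices of $Z$ and $X$ are $(\dim Z+\delta(Z))/2$ and $(n+\delta)/2$, and they differ by $j$. So the determinant of this map has no zero. Thus $\PP V$ is transversal to $Z$ along $X$, and $X$ is a connected component of $Z\cap\PP V$. This intersection is connected because $j<\dim Z$. $\Box$

\medskip
{\it Proof of Theorem 1}. The manifold $X$ is QEL and linearly normal. We may assume $e(X)>0$. By Lemma 1 and Proposition 1, the form $II_x$ is linearly presented, with base scheme $Y=X_x$. By Theorem 3 (3) and Proposition 3, $Y$ is a linear section of some $Y_0$ in the table.

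Since $Y$ is the base scheme of $II_x=\pi\circ q$, the map ${\rm Bl}_Y\PP T\to\PP N$ is a morphism. It factors through a finite morphism $W\to\PP N$. By (\ref{blow}) its fibers are connected, so $\pi$ is injective on $\hat W$. By Proposition 6, $X$ is a linear section of $Z$ of codimension $\delta(Z)-\delta\leq\delta(Z)-3$. $\Box$

\medskip
{\it Proof of the Corollary}. We have $\dim\PP V\leq2n-1$. If $X$ is filling, then $\delta\geq2$, and either $X$ is a hyperquadric or Proposition 3 applies to $X$ itself. Otherwise $\delta\geq3$ and Theorem 1 applies. For $m\geq7$, the codimension of $Gr(2,m)$ is at least its dimension, which excludes these Grassmannians and their sections. $\Box$

\medskip
{\it Proof of Theorem 2}. (1) Assume $e(X)>0$, and put $Y=X_x$. The normal space $N$ has dimension $e(X)+1=2e(Y)+1$. By Lemma 2, Proposition 5 applies to $q=II_x$. Together with Proposition 4, it gives $e(Y)\leq2$. So $e(X)=2$ or $4$. As $X$ is prime, Lemma 3 identifies it.

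(2) Replace $X$ by its linearly normal embedding. It is still LQEL, with the same $\delta$, and it is not filling. So $e(X)>0$ and $\dim N\geq e(X)+2$. The variety of lines $Y$ is a filling QEL manifold with defect $\delta-2\geq3$ and $e(Y)>0$. By (1), it is a linear section of $Gr(2,5)$ or ${\bf S}_{10}$.

In the first case $\dim N_0=5=e(X)+1$, which contradicts the surjectivity of $\pi$. In the second case $\dim N_0=10=e(X)+2$, so $\pi$ is an isomorphism. By Proposition 6, $X$ is a linear section of ${\bf OP}_2$. $\Box$

\medskip
{\bf Remark} Suppose that $\delta=3$ or $4$ and $SX\neq\PP V$. Without linear syzygies, the scheme $\{\rho=0\}$ in Proposition 2 may be larger than $P$, and ${\cal Q}$ need not be locally free. Quadratic Cremona transformations with smooth base locus do exist for $e=6$ ([ES]). We do not know whether such a transformation with $e\geq6$ can arise from an LQEL manifold with $\delta\geq3$.

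\bigskip
{\bf References}

\medskip
[E] Ein, L.: Varieties with small dual varieties, I. Invent. Math. {\bf 86} (1986) 63--74

[ES] Ein, L. and Shepherd-Barron, N.: Some special Cremona transformations. Amer. J. Math. {\bf 111} (1989) 783--800

[Fj] Fujita, T.: {\it Classification theories of polarized varieties}. London Math. Soc. Lecture Note Ser. {\bf 155}, Cambridge 1990

[Fu] Fu, B.: Inductive characterizations of hyperquadrics. Math. Ann. {\bf 340} (2008) 185--194

[GH] Griffiths, P. and Harris, J.: Algebraic geometry and local differential geometry. Ann. scient. \'Ec. Norm. Sup. {\bf 12} (1979) 355--452

[GHS] Graber, T., Harris, J. and Starr, J.: Families of rationally connected varieties. J. Amer. Math. Soc. {\bf 16} (2003) 57--67

[HY] Hwang, J.-M. and Yamaguchi, K.: Characterization of Hermitian symmetric spaces by fundamental forms. Duke Math. J. {\bf 120} (2003) 621--634

[IR1] Ionescu, P. and Russo, F.: Varieties with quadratic entry locus, II. Compositio Math. {\bf 144} (2008) 949--962

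[IR2] Ionescu, P. and Russo, F.: Conic-connected manifolds. J. reine angew. Math. {\bf 644} (2010) 145--157

[IR3] Ionescu, P. and Russo, F.: Manifolds covered by lines, defective manifolds and a restricted Hartshorne conjecture. arXiv:0909.2763

[IR4] Ionescu, P. and Russo, F.: On dual defective manifolds. arXiv:1209.2049

[L1] Landsberg, J. M.: On the infinitesimal rigidity of homogeneous varieties. Compositio Math. {\bf 118} (1999) 189--201

[L2] Landsberg, J. M.: Griffiths--Harris rigidity of compact Hermitian symmetric spaces. J. Differential Geom. {\bf 74} (2006) 395--405

[LV] Lazarsfeld, R. and Van de Ven, A.: {\it Topics in the geometry of projective space}. DMV Seminar {\bf 4}, Birkh\"auser 1984

[Mk] Mok, N.: Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents. Third International Congress of Chinese Mathematicians, AMS and International Press (2008) 41--61

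[Mu] Mukai, S.: Biregular classification of Fano 3-folds and Fano manifolds of coindex 3. Proc. Nat. Acad. Sci. USA {\bf 86} (1989) 3000--3002

[R1] Russo, F.: Varieties with quadratic entry locus, I. Math. Ann. {\bf 344} (2009) 597--617

[V] Vermeire, P.: Some results on secant varieties leading to a geometric flip construction. Compositio Math. {\bf 125} (2001) 263--282

[W] Watanabe, K.: Quadratic varieties of small codimension. arXiv:2405.04002

[Z] Zak, F. L.: {\it Tangents and secants of algebraic varieties}. Transl. Math. Monographs {\bf 127}, Amer. Math. Soc. 1993

\end{document}
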